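\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lem}[Teo]{Lemma}
\newtheorem{Pro}[Teo]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Pansu's theorem has no converse]{Pansu's theorem has no converse in noncommutative stratified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a noncommutative stratified group. We construct a null subset of $\G$ that contains a point of Pansu differentiability of every Lipschitz map from $\G$ to itself. This is the opposite of the Euclidean behaviour. The same set works for Lipschitz maps into any homogeneous group whose horizontal differential has a kernel almost everywhere. In Euclidean space the method gives a null set containing a point of differentiability of every Lipschitz map that has constant Jacobian or is a gradient.
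\end{abstract}

\maketitle

\section{Introduction}

Stratified groups, also called Carnot groups, are the local models of sub-Riemannian geometry and the large scale models of groups of polynomial growth \cite{LD}. Much of what is known about their metric geometry rests on Pansu's extension of Rademacher's theorem \cite{Pan}. We state it for the graded targets allowed in \cite{MR}.

\begin{Teo}\label{pansu}
A Lipschitz map from an open subset of a stratified group to a homogeneous group is differentiable almost everywhere.
\end{Teo}

Magnani, Pinamonti and Speight \cite{MPS} analysed this theorem pointwise. They showed that the passage from directional derivatives to differentiability can fail only on a $\sigma$-porous set. This leaves open how large the whole exceptional set can be, that is, whether the theorem has a converse:
\begin{quote}
Given a null set $N\subset\G$, is there a Lipschitz map $f\colon\G\to\G$ that is differentiable at no point of $N$?
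\end{quote}

For $\G=\R^r$ the answer is yes. This is due to Zahorski \cite{Zah} for $r=1$ and to Alberti, Cs\"ornyei and Preiss \cite{ACP} for $r=2$. It was announced by Cs\"ornyei and Jones for $r\ge3$. The converse fails if the target has smaller dimension than the domain, by theorems of Preiss \cite{Pre} and of Preiss and Speight \cite{PS}.

In noncommutative groups, null sets containing a point of differentiability of every \emph{real valued} Lipschitz function were found in the Heisenberg groups \cite{PiS1}, in groups of step two \cite{LPS} and in certain groups of higher step \cite{PiS2}. On the other hand, the converse for \emph{measures} holds in Euclidean spaces \cite{DR} and in all stratified groups \cite{DMMPR}: if every Lipschitz function is differentiable $\mu$-almost everywhere, then $\mu$ is absolutely continuous. As far as we know, the question above had not been answered for any noncommutative group. Our main result answers it for all of them.

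\begin{Teo}\label{main}
Let $\G$ be a noncommutative stratified group. There is a $G_\delta$ set $N\subset\G$ of Haar measure zero such that, for every nonempty open $\Omega\subset\G$, every Lipschitz map $f\colon\Omega\to\G$ is differentiable at some point of $N\cap\Omega$.
\end{Teo}

No assumption is made on the step, on the rigidity of $\G$, or on the rank of $Df$. The set $N$ is described in Section~\ref{nullset}, and its definition makes sense in every stratified group. Maps with degenerate differential can be treated for arbitrary targets.

\begin{Teo}\label{degenerate}
Let $\G$ be a stratified group, $\M$ a homogeneous group and $\Omega\subset\G$ a nonempty open set. Suppose $f\colon\Omega\to\M$ is Lipschitz and, for almost every $x$, the restriction of $Df(x)$ to the first layer is not injective. Then $f$ is differentiable at some point of $N\cap\Omega$.
\end{Teo}

The first layer of $\M$ may have any finite dimension. For $\G=\R^r$ and $\M=\R^{r-1}$ we recover the existence of the null set of \cite{PS}, without the dimension bound proved there. For the Heisenberg group $\mathbb H^k$, the two theorems cover every stratified target of rank at most $2k$ other than $\R^{2k}$. Indeed, if a homogeneous homomorphism into such a target is injective on the first layer, then it is onto, so the target is $\mathbb H^k$ or $\R^{2k}$.

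The method also shows that the Euclidean converse is destroyed by a single differential constraint.

\begin{Teo}\label{euclid}
Let $\G=\R^r$ with $r\ge2$, let $\Omega$ be a nonempty open set and let $f\colon\Omega\to\R^r$ be Lipschitz. Assume one of the following:
\begin{enumerate}
\item $\det Df$ agrees almost everywhere with a continuous function;
\item $\langle C_0,Df\rangle=0$ almost everywhere, for some constant matrix $C_0\ne0$.
\end{enumerate}
Then $f$ is differentiable at some point of $N\cap\Omega$. In particular, every $C^{1,1}$ function is twice differentiable at some point of $N$.
\end{Teo}

Here is why noncommutativity matters. A self-map of $\R^r$ can compress a thin slab in the normal direction, and so make its derivative oscillate without increasing the Lipschitz constant. In a noncommutative group, a compression in a noncentral direction also changes the differential on the higher layers, and a Piola identity detects this. Essentially only shears remain. For a suitably oriented slab, a shear increases a bounded functional of the derivative, so shears of a fixed size cannot occur infinitely often.

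The idea of finding points of differentiability by increasing a functional of the derivative comes from \cite{Pre,LPT,PS}, and our quadratic penalties are those of Borwein and Preiss \cite{BP}. In those differentiability proofs one moves along curves or surfaces, and porous sets are a principal difficulty. We use singular doubling measures instead, namely Riesz products stopped at a Calder\'on--Zygmund stopping time. The Piola identity is a case of the pullback theorem of Kleiner, M\"uller and Xie \cite{KMX}. We do not estimate the Hausdorff dimension of $N$, and we do not settle the problem for all pairs $(\G,\M)$.

The paper is organized as follows. Section~\ref{prelim} contains the definitions and the construction of $N$. In Section~\ref{lebesgue} we prove a general criterion for $N$ to contain a Lebesgue point. In Section~\ref{diff} we deduce Theorems~\ref{main}, \ref{degenerate} and~\ref{euclid}. Section~\ref{appendix} proves two technical lemmas.

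\section{Preliminaries}\label{prelim}

\subsection{Stratified groups and differentiability}

A \emph{homogeneous group} is a simply connected nilpotent Lie group $\M$ with graded Lie algebra $H_1\oplus H_2\oplus\cdots$, dilations $\delta_s$, and a left invariant homogeneous distance. It is \emph{stratified} if the first layer generates the Lie algebra. We use exponential coordinates, so that $x^{-1}=-x$ and $x^k=kx$. We write $\pi$ and $\pi_2$ for the projections onto the first two layers.

Throughout, $\G=V_1\oplus V_2\oplus\cdots$ is stratified and $\Omega\subset\G$ is open and nonempty. First layers carry scalar products, and $d$ is the Carnot--Carath\'eodory distance. Lebesgue measure is a Haar measure, and $|B(x,s)|=s^Q|B(0,1)|$. A vector of $\G$ is identified with the corresponding left invariant field. Linear maps carry the Hilbert--Schmidt product, and $v\otimes e$ is the map $X\mapsto\langle e,X\rangle v$.

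An \emph{h-homomorphism} $L\colon\G\to\M$ is a homomorphism commuting with dilations. It is linear, preserves the layers, and is determined by $A_L=L|_{V_1}$. For a Lipschitz map $f\colon\Omega\to\M$ put
\[
f^{x,s}(y)=\delta_{1/s}\big(f(x)^{-1}f(x\delta_sy)\big).
\]
A \emph{blow-up} of $f$ at $x$ is a locally uniform limit of $f^{x,s}$ along a sequence $s\to0$. By the Arzel\`a--Ascoli theorem, every such sequence has a subsequence along which the limit exists. The map $f$ is \emph{differentiable} at $x$ if it has only one blow-up there and this is an h-homomorphism $Df(x)$. We write $\nabla f=A_{Df}$. Then $\nabla f\,X$ is the distributional derivative $X(\pi\circ f)$ for $X\in V_1$.

\begin{Lem}\label{lift}
\begin{enumerate}
\item A Lipschitz curve $\gamma$ in $\M$ is determined by $\gamma(0)$ and $\pi\circ\gamma$.
\item If $f\colon\Omega\to\M$ is Lipschitz and $\fint_{B(x,s)}|\nabla f-A|\to0$ as $s\to0$, for some linear map $A$, then $f$ is differentiable at $x$.
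\end{enumerate}
\end{Lem}

\begin{proof}
Suppose two Lipschitz curves agree in the layers below the $k$-th, where $k\ge2$. For both curves, the $k$-th component of $\gamma(t)^{-1}\gamma(t')$ is $O(|t-t'|^k)$. It equals $\gamma_k(t')-\gamma_k(t)$ plus a polynomial in the lower components. So the difference of the $k$-th components of the curves has increments $O(|t-t'|^k)$ and is constant. This proves (1).

In (2), every blow-up $F$ satisfies $F(0)=0$ and $\pi\circ F=A\circ\pi$. By (1), only one Lipschitz map has these properties. They are shared by $F(y)^{-1}F(y\,\cdot)$ and by $\delta_{1/s}\circ F\circ\delta_s$. Hence $F$ is unique and is an h-homomorphism.
\end{proof}

\subsection{The null set}\label{nullset}

Let $\omega_j=2^{j!}$ and, for $2\le k\le J$,
\[
p_{k,J}(t)=\prod_{j=k}^J\Big(1+\tfrac12\cos(\omega_jt)\Big).
\]
As $J\to\infty$, the measures $p_{k,J}(t)\,dt$ converge weakly to a measure $\nu_k$ on $\R$ that is singular with respect to Lebesgue measure. This is the classical theorem on Riesz products \cite[Chapter V, \S7]{Zyg}. Fix a Lebesgue null Borel set $T\subset\R$ on which all the $\nu_k$ are concentrated.

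Fix a countable dense subset $\cE$ of the unit sphere of $V_1$. For a unit vector $e\in V_1$ let $t_e(x)=\langle e,\pi(x)\rangle$. Then $Xt_e=\langle e,X\rangle$ for $X\in V_1$.

\begin{Def}
$N$ is any null $G_\delta$ set containing the null set $\bigcup_{e\in\cE}t_e^{-1}(T)$.
\end{Def}

\subsection{Admissible functions}

Let $\|\psi\|_{C^2}$ be the supremum of $|\psi|$, $|X\psi|$ and $|XY\psi|$ over unit vectors $X,Y\in V_1$.

\begin{Def}
A function $u\in L^\infty(\Omega)$ is \emph{neutral} for a unit vector $e\in V_1$ if for every compact $K\subset\Omega$ there is $C_K$ such that
\[
\Big|\int u\,\psi\cos(\omega t_e)\Big|\le\frac{C_K}{\omega}\|\psi\|_{C^2}
\]
for all $\omega\ge1$ and all smooth $\psi$ supported in $K$. A function is \emph{admissible} if it is the limit in $L^\infty(\Omega)$ of functions each of which is neutral for some $e\in\cE$.
\end{Def}

\begin{Lem}\label{adm}
Let $f\colon\Omega\to\M$ be Lipschitz, and let $W\colon\Omega\to V_1$ be a bounded vector field with zero distributional divergence. Let $e\in V_1$ be a unit vector and $B\colon V_1\to H_1$ a linear map with $Be=0$. Then $\langle B,\nabla f\rangle+a\langle e,W\rangle+b$ is admissible for all $a,b\in\R$.
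\end{Lem}

\begin{proof}
If $\varphi$ is a real Lipschitz function and $X\in V_1$ is orthogonal to $e$, then
\[
\int X\varphi\,\psi\cos(\omega t_e)=-\int\varphi\,X\psi\cos(\omega t_e)=\frac1\omega\int e(\varphi\,X\psi)\sin(\omega t_e).
\]
So $\langle B,\nabla f\rangle$ is neutral for $e$. Testing the divergence of $W$ against $\psi\sin(\omega t_e)$ gives
\[
\omega\int\langle e,W\rangle\psi\cos(\omega t_e)=-\int(W\psi)\sin(\omega t_e).
\]
So $\langle e,W\rangle$ is neutral for $e$. Taking $W=e$ shows that constants are neutral too. Finally, approximate $e$ by $e'\in\cE$ and $B$ by $B-Be'\otimes e'$.
\end{proof}

The fields $W$ that we need come from the adjugate of the differential. Fix a unit vector $\eta\in V_1$, not central if $\G$ is noncommutative. For an h-homomorphism $L\colon\G\to\G$, let $j_L$ be the determinant of $L$ on $[\G,\G]$, with $j_L=1$ if $\G$ is commutative. Put
\begin{equation}\label{defW}
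W_L=\adj(L)\eta=j_L\adj(A_L)\eta\in V_1,\qquad\text{so that}\qquad A_LW_L=(\det L)\eta.
\end{equation}
The next two lemmas are proved in Section~\ref{appendix}.

\begin{Lem}\label{piola}
If $f\colon\Omega\to\G$ is Lipschitz, then $W_{Df}$ has zero divergence. If $f_k\to F$ locally uniformly, with bounded Lipschitz constants, then $W_{Df_k}\to W_{DF}$ as distributions.
\end{Lem}

\begin{Lem}\label{ideal}
If $\varphi\colon\G\to\R$ is Lipschitz and $X\varphi=0$ for all $X\in V_1$ orthogonal to $e$, then $\varphi$ is a function of $t_e$.
\end{Lem}

\section{Lebesgue points can be found in the null set}\label{lebesgue}

The first proposition is a single step of our construction. Starting from a Lebesgue point, we either enter a prescribed neighbourhood of $N$ at almost no cost, or obtain a definite gain. In both cases the gain controls the oscillation at all small scales.

\begin{Pro}\label{step}
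There is $c>0$, depending only on $\G$, with the following property. Let $h$ be admissible, let $D\colon\Omega\to[0,1]$ be measurable, and let $x_0\in\Omega$ satisfy
\[
\lim_{s\to0}\fint_{B(x_0,s)}(|h|+D)=0.
\]
Let $U\supset N$ be open, let $Z$ be a null set, and let $\ep,\delta>0$. Then for every sufficiently small $R>0$ there are $x\in B(x_0,R/4)\setminus Z$ and $m\ge0$ such that:
\begin{enumerate}
\item[(a)] $h(x)+D(x)\ge cm^2-\delta$;
\item[(b)] $\fint_{B(x,s)}D\le\max\{m,\ep\}$ for $0<s\le R$;
\item[(c)] either $m>\ep$, or $m=0$ and $x\in U$.
\end{enumerate}
\end{Pro}

\begin{proof}
Constants $C$ depend only on $\G$. For a ball $B$, we write $aB$ for the concentric ball with $a$ times the radius.

\emph{Step 1: bad balls.} Let $R\le1$ be so small that $K=\overline{B(x_0,6R)}\subset\Omega$ and $\fint_{B(x_0,s)}D\le5^{-Q}\ep$ for $s\le5R$. Let $\gamma\in(0,1/100)$ be small; it is fixed at the end. Choose $e\in\cE$ and a function $\tilde h$, neutral for $e$, with $\|h-\tilde h\|_\infty\le\gamma$. Choose $\sigma<R/4$ with
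\[
\fint_{B(x_0,5\sigma)}(|h|+D)\le\min\{\gamma,(\gamma/5)^Q\ep\}.
\]
Let $B_0=B(x_0,\sigma)$. Fix a smooth $C/\sigma$-Lipschitz function $\phi\colon\G\to[0,1]$, supported in $B_0$ and equal to $1$ on $\frac12B_0$.

Call a ball $B=B(y,s)$ \emph{bad} if $s\le R$, $3B$ meets $B_0$, and $\fint_BD>\ep$. Such a ball lies in $B(x_0,5\max\{s,\sigma\})$. The choices of $R$ and $\sigma$ therefore force $s<\gamma\sigma$, and so $16B\subset2B_0$. Put
\[
M(x)=\sup\Big\{\fint_BD:\ B\text{ is bad and }x\in3B\Big\},
\]
with $M(x)=0$ if there is no such ball. Then $M$ is lower semicontinuous and takes values in $\{0\}\cup(\ep,1]$.

\emph{Step 2: the weight.} Let $3\le k\le J$ and $s_j=1/\omega_{j-1}$. For $k\le j\le J$ choose a smooth function $\chi_j\colon\G\to[0,1]$ such that:
\begin{itemize}
\item $\chi_j=0$ on every bad ball of radius at least $s_j$;
\item $\chi_j=1$ on $\{M=0\}$;
\item the horizontal derivatives of $\chi_j$ of order $i\le2$ are bounded by $Cs_j^{-i}$.
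\end{itemize}
To obtain $\chi_j$, take the $s_j$-neighbourhood of the union of those balls, and convolve the indicator of its complement on the right with a mollifier supported in $B(0,s_j)$. Put $\chi_j=0$ for $j>J$, and define
\[
w_{k-1}=1,\qquad w_j=w_{j-1}\Big(1+\tfrac12\chi_j\cos(\omega_jt_e)\Big),\qquad w=w_J.
\]

By the Leibniz rule, $\|\chi_iw_{i-1}\|_{C^2}\le C2^i\omega_{i-1}^2$. Let $u$ be either $1$ or $\tilde h$, and let $\psi$ be smooth and supported in $K$. By neutrality,
\[
\Big|\int u\psi\,(w_i-w_{i-1})\Big|\le CC_K\,2^i\,\frac{\omega_{i-1}^2}{\omega_i}\,\|\psi\|_{C^2}.
\]
Recall that $\omega_i=\omega_{i-1}^i$. Summing over $i\ge j$, we see that if $k$ is large, independently of $J$, then
\begin{equation}\label{osc}
\Big|\int u\psi\,(w-w_{j-1})\Big|\le2^{-j}s_j^{Q+2}\|\psi\|_{C^2}\qquad\text{for all }j\ge k.
\end{equation}
Apply this with $j=k$ to $\phi$, and to a cutoff equal to $1$ on $2B_0$ and supported in $3B_0$. We can then fix $k$ so large that, for every $J$,
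\begin{equation}\label{mass}
\int\phi w\ge\frac{\sigma^Q}{C},\qquad\int_{2B_0}w\le C\sigma^Q,\qquad\Big|\int h\phi w\Big|\le C\gamma\sigma^Q.
\end{equation}

\emph{Step 3: a maximal inequality.} Let $B=B(y,s)$ be bad, and let $j\ge k$ be the least index with $s_j\le s$. Then $w=w_{j-1}$ on $B$.

We claim that $w_{j-1}$ is comparable to $w_{j-1}(y)$ on $16B$, up to a factor $C$. This is trivial if $j=k$. Otherwise $s<s_{j-1}=1/\omega_{j-2}$. The logarithm of the product of the factors with index at most $j-2$ is $C\omega_{j-2}$-Lipschitz, and the factor with index $j-1$ lies in $[\frac12,\frac32]$. The claim follows.

Apply \eqref{osc} with $u=1$ to a cutoff $\psi$ equal to $1$ on $15B$, supported in $16B$, and satisfying $\|\psi\|_{C^2}\le Cs^{-2}$. Since $w_{j-1}\ge2^{-j}$ and $s_j\le s$, we obtain
\[
\int_{15B}w\le C\,w_{j-1}(y)\,s^Q\le C|B|\inf_Bw.
\]
The oscillation of $\phi$ on $15B$ is at most $C\gamma$. Hence, if $\fint_BD>t>0$,
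\[
\int_{15B}\phi w\le\frac Ct\int_B(\phi D+\gamma)\,w.
\]

The set $\{M>t\}$ is the union of the balls $3B$ over all bad $B$ with $\fint_BD>t$. By Vitali's covering lemma, it is covered by balls $15B$ coming from a disjoint subfamily. Let $\mu$ be the probability measure proportional to $\phi w\,dx$. Using \eqref{mass}, we get
\[
\mu\{M>t\}\le\frac Ct\Big(\int D\,d\mu+\gamma\Big).
\]
Multiply by $2t$ and integrate over $0<t<1$. Together with the last estimate of \eqref{mass}, this gives a constant $c>0$, depending only on $\G$, such that
\begin{equation}\label{mean}
\int\big(h+D-cM^2\big)\,d\mu\ge-C\gamma.
\end{equation}

\emph{Step 4: choice of the point.} On $\{M=0\}$ we have $w=p_{k,J}(t_e)$. The function $t_e$ is a linear coordinate on $\G$. So, as $J\to\infty$, the measures $\phi\,p_{k,J}(t_e)\,dx$ converge weakly to a measure concentrated on $t_e^{-1}(T)\subset U$. As $\G\setminus U$ is closed, we can fix $J$ such that the set $S=\{M=0\}\setminus U$ has $\mu(S)\le\gamma$.

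By \eqref{mean}, the integral of $h+D-cM^2$ over $\G\setminus S$ is at least $-(C+\|h\|_\infty+1)\gamma$. Choose $\gamma$ so small that this exceeds $-\delta/2$. Since $\mu(\G\setminus S)\ge\frac12$ and $\mu(Z)=0$, there is $x\in B_0\setminus(S\cup Z)$ satisfying (a) with $m=M(x)$. Property (c) holds because $x\notin S$. Property (b) holds because a ball $B(x,s)$ with $s\le R$ and $\fint_{B(x,s)}D>\ep$ is bad.
\end{proof}

We now iterate this step. Let $\cK$ be a compact subset of a Euclidean space, and let $g\colon\Omega\to\cK$ be measurable. Let $\Theta$ be a closed ball in a Euclidean space, let $\Phi\colon\cK\times\Theta\to[-\infty,\infty)$ be upper semicontinuous, and let $\lambda>0$. We make two assumptions.
\begin{enumerate}
\item[(H1)] For $P\in\Theta$ and $L\in\cK$, the function $\theta\mapsto\Phi(L,\theta)-\lambda|\theta-P|^2$ has a finite maximum $\Phi_P(L)$ on $\Theta$. It is attained at a single point $\theta_P(L)$, which is continuous in $(P,L)$.
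\item[(H2)] For $P\in\Theta$ and $L_0\in\cK$, there is a continuous $\ell\colon\cK\to\R$ such that $\ell(L_0)=0$, $\ell\circ g$ is admissible, and
\[
\Phi_P(L)-\Phi_P(L_0)\ge\ell(L)+\tfrac14|\theta_P(L)-\theta_P(L_0)|^2\qquad\text{for all }L\in\cK.
\]
\end{enumerate}

\begin{Pro}\label{select}
Assume \emph{(H1)} and \emph{(H2)}. Let $x_1$ be a Lebesgue point of $g$ and let $\vartheta\in\Theta$. Then there are $x\in N\cap\Omega$ and $P,\theta_*\in\Theta$ such that
\[
\lim_{s\to0}\fint_{B(x,s)}|\theta_P\circ g-\theta_*|^2=0,\qquad\max_{L\in\cK}\Phi(L,\theta_*)\ge\Phi(g(x_1),\vartheta)-\lambda.
\]
\end{Pro}

\begin{proof}
Write $N=\bigcap_kU_k$ with $U_k$ open, and put $a=\min\{\frac14,(\diam\Theta)^{-2}\}$. For a sequence of \emph{anchors} $\mathbf P=(P_j)_{j\ge1}$ in $\Theta$, define
\[
\Psi(L,\mathbf P)=\max_{\theta\in\Theta}\Big(\Phi(L,\theta)-\lambda\sum_j2^{-j}|\theta-P_j|^2\Big).
\]
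This quantity is bounded above. With $\bar P=\sum_j2^{-j}P_j\in\Theta$, it differs from $\Phi_{\bar P}(L)$ by a term independent of $L$, and the maximum is attained at $\theta_{\bar P}(L)$.

We construct Lebesgue points $x_i$ of $g$, changing the anchors as we go. Initially all anchors equal $\vartheta$, and a counter is set to $k_1=1$. Stage $i$ has two parts.

\emph{Moving the anchors.} Suppose the maximizer $\theta$ for $g(x_i)$ satisfies $|\theta-P_j|>1/j$ for some $j\le i$. Then we replace $P_j$ by $\theta$ and recompute the maximizer. This increases $\Psi(g(x_i),\mathbf P)$ by at least $\lambda2^{-j}j^{-2}$, so after finitely many replacements no such $j$ remains. Let $\bar P_i$ and $\theta_i$ be the resulting mean and maximizer.

\emph{Moving the point.} Take $\ell$ from (H2) for $\bar P_i$ and $g(x_i)$. Apply Proposition~\ref{step} at $x_i$ with
\[
h=\ell\circ g,\quad D=D_i:=a|\theta_{\bar P_i}\circ g-\theta_i|^2,\quad U=U_{k_i},\quad\ep=1/k_i,\quad\delta=\lambda2^{-i},
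\]
and with $Z$ the set of non-Lebesgue points of $g$. Choose the radius $R_i$ so that $B(x_i,R_i)\subset\Omega$ and, if $i>1$, $R_i\le R_{i-1}/4$. If the previous stage ended with $m_{i-1}=0$, require also $B(x_i,R_i)\subset U_{k_{i-1}}$. We obtain a point $x_{i+1}$ and a number $m_i$. By (H2) and (a), passing from $x_i$ to $x_{i+1}$ increases $\Psi$ by at least $cm_i^2-\lambda2^{-i}$. Put $k_{i+1}=k_i+1$ if $m_i=0$, and $k_{i+1}=k_i$ otherwise.

The total loss in $\Psi$ is at most $\lambda$, and $\Psi$ is bounded above. Hence $\sum_im_i^2<\infty$, and each anchor moves only finitely often. The first fact and (c) give $k_i\to\infty$. The second shows that $\bar P_i$ converges to some $P$. It also shows that, for each $j$, the points $\theta_i$ eventually stay within $1/j$ of a fixed point. So $\theta_i$ converges to some $\theta_*$. The second assertion follows from $\Phi(g(x_i),\theta_i)\ge\Phi(g(x_1),\vartheta)-\lambda$ and upper semicontinuity.

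The points $x_i$ converge to a point $x$ with $d(x,x_i)\le R_i/3$ for all $i$. Thus $x\in\Omega$ and $x\in U_k$ for every $k$. If $R_{i+1}/2\le s\le R_i/2$, then $B(x,s)\subset B(x_{i+1},2s)$, and (b) gives
\[
\fint_{B(x,s)}D_i\le2^Q\max\{m_i,1/k_i\}.
\]
The right side tends to $0$. Since $\theta_{\bar P_i}\to\theta_P$ uniformly on $\cK$, the first assertion follows.
\end{proof}

\section{From Lebesgue points to differentiability}\label{diff}

\subsection{Maps with degenerate differential}

\begin{Lem}\label{primal}
Let $f\colon\Omega\to\M$ be Lipschitz, and suppose $\nabla f$ lies almost everywhere in a compact set $\cK$ of linear maps $V_1\to H_1$. Let $\Phi_0\colon\cK\to\R$ be continuous. Suppose that for every $A_0\in\cK$ and every linear map $E$ with $|E|\le\frac12$ there is a noninjective linear map $B$ such that
\begin{equation}\label{support}
\Phi_0(A)-\Phi_0(A_0)+\langle E,A-A_0\rangle\ge\langle B,A-A_0\rangle+|A-A_0|^2\quad\text{for all }A\in\cK.
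\end{equation}
Then $f$ is differentiable at some point of $N\cap\Omega$.
\end{Lem}

\begin{proof}
Let $\Theta$ be a ball containing $\cK$. Put $\Phi(A,\theta)=\Phi_0(A)$ if $\theta=A$, and $\Phi(A,\theta)=-\infty$ otherwise. Then (H1) holds with $\theta_P(A)=A$. With $E=2\lambda(P-A_0)$,
\[
\Phi_P(A)-\Phi_P(A_0)=\Phi_0(A)-\Phi_0(A_0)+\langle E,A-A_0\rangle-\lambda|A-A_0|^2.
\]
For small $\lambda$, (H2) for $g=\nabla f$ follows from \eqref{support} and Lemma~\ref{adm}. Now apply Proposition~\ref{select} and Lemma~\ref{lift}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{degenerate}]
Let $\cK$ consist of the noninjective maps of norm at most $\|\nabla f\|_\infty$. Put $\Phi_0(A)=\|A\|_*+|A|^2$, where $\|A\|_*$ is the sum of the singular values. The corners of this norm at noninjective maps will absorb the perturbation $E$.

Fix $A_0$ and $E$, and a unit vector $e\in\ker A_0$. Let $U_0$ be the partial isometry in the polar decomposition of $A_0$, and let $\Pi$ be the orthogonal projection onto the image of $A_0$. The map $U_0+2A_0$ sends $(\ker A_0)^\perp$ bijectively onto that image, with singular values at least $1$. Hence there is $y\in(\ker A_0)^\perp$ with
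\[
(U_0+2A_0+\Pi E)y=-\Pi Ee,\qquad|y|\le1.
\]
Put $z=-(I-\Pi)E(e+y)$ and $U=U_0+z\otimes e$. Since $|z|\le1$, the operator norm of $U$ is at most $1$. So $\|A\|_*\ge\langle U,A\rangle$ for all $A$, with equality at $A_0$. Therefore $B=U+2A_0+E$ satisfies \eqref{support}. Moreover $B(e+y)=0$, so Lemma~\ref{primal} applies.
\end{proof}

\subsection{Maps whose differential is somewhere invertible}

Let $f\colon\Omega\to\G$ be Lipschitz. Let $\cK$ be the compact set of h-homomorphisms $\G\to\G$ whose Lipschitz constant is at most that of $f$. It contains the differentials of $f$ and of all its blow-ups.

\begin{Lem}\label{face}
Suppose $Df$ is invertible on a set of positive measure. Then there are $x\in N\cap\Omega$, a nonempty compact set $\cZ\subset\cK$ and a unit vector $e\in V_1$ such that:
\begin{enumerate}
\item $\fint_{B(x,s)}\dist(Df,\cZ)\to0$ as $s\to0$, and every blow-up $F$ of $f$ at $x$ has $DF\in\cZ$ almost everywhere;
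\item if $L,L'\in\cZ$ are distinct, then
\[
A_{L'}=A_L+v\otimes e,\qquad j_{L'}=j_L\ne0,\qquad\det L'\ne\det L,
\]
for some $v\in V_1$, which is not central if $\G$ is noncommutative.
\end{enumerate}
\end{Lem}

\begin{proof}
Here $\lambda>0$ is small, and constants may depend on $f$ but not on $\lambda$. For a linear map $A\colon V_1\to V_1$ and $m\in V_1$, put
\[
A\wedge m=\sum_iAX_i\otimes(X_i\wedge m)\in V_1\otimes\Lambda^2V_1,
\]
where $(X_i)$ is an orthonormal basis of $V_1$. If $m\ne0$, this vanishes exactly when $A$ has the form $v\otimes m$.

Let $\Lambda$ be an upper bound for $|A_L|$ and $|W_L|$ on $\cK$. Let $\Theta$ be the ball of radius $2\Lambda$ about the origin in $V_1\times(V_1\otimes\Lambda^2V_1)$. For $\theta=(m,B)$ define
\[
\Phi(L,\theta)=\langle m,W_L\rangle+\lambda\langle B,A_L\wedge m\rangle-\tfrac12|m|^2-\tfrac12|B|^2.
\]
For small $\lambda$ and $P\in\Theta$, the quadratic function $\theta\mapsto\Phi(L,\theta)-\lambda|\theta-P|^2$ has Hessian at most $-\frac12I$. Its critical point is
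\begin{equation}\label{near}
\theta_P(L)=(W_L,0)+O(\lambda),
\end{equation}
which is interior to $\Theta$. This gives (H1).

The concavity also gives the inequality in (H2), with
\[
\ell(L)=\Phi(L,\theta_0)-\Phi(L_0,\theta_0),\qquad\theta_0=(m_0,B_0)=\theta_P(L_0).
\]
The linear form $A\mapsto\langle B_0,A\wedge m_0\rangle$ vanishes on all maps $v\otimes m_0$. So it equals $\langle B',A\rangle$ for some $B'$ with $B'm_0=0$. Hence $\ell\circ Df$ is admissible by Lemmas~\ref{adm} and~\ref{piola}; it is zero if $m_0=0$.

Fix a Lebesgue point $x_1$ of $Df$ at which $Df$ is invertible, and put $\vartheta=(W_{Df(x_1)},0)$. Then $\Phi(Df(x_1),\vartheta)=\frac12|W_{Df(x_1)}|^2$ is positive and independent of $\lambda$. Proposition~\ref{select} gives $x$, $P=(P',P'')$ and $\theta_*=(m,B)$. Since $\Phi(L,\theta_*)\le C|m|$ for all $L$, its second assertion yields $|m|\ge1/C$ for small $\lambda$. Put
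\[
e=m/|m|,\qquad\cZ=\{L\in\cK:\theta_P(L)=\theta_*\}.
\]
By compactness, $\cZ$ is nonempty and the first part of (1) holds.

Define $\Gamma(A)\in V_1$ by $\langle\Gamma(A),m'\rangle=\langle B,A\wedge m'\rangle$ for all $m'\in V_1$. Writing out the critical point equations, we see that $L\in\cK$ belongs to $\cZ$ exactly when
\begin{equation}\label{EL}
\lambda A_L\wedge m=B+2\lambda(B-P''),\qquad W_L+\lambda\Gamma(A_L)=m+2\lambda(m-P').
\end{equation}
These equations are affine in $(A_L,W_L)$. Since $Df^{x,s}(y)=Df(x\delta_sy)$, the maps $f^{x,s}$ satisfy them up to an error that tends to $0$ in $L^1_{\rm loc}$. Both $\nabla f^{x,s}$ and, by Lemma~\ref{piola}, $W_{Df^{x,s}}$ pass to the limit as distributions along any blow-up sequence. This proves the rest of (1).

Let $L\ne L'$ lie in $\cZ$, and write $A,W$ and $A',W'$ for the associated objects. By \eqref{near}, $\langle e,W\rangle\ge1/C$ for small $\lambda$. The first equation in \eqref{EL} gives $A'-A=v\otimes e$ with $v\ne0$. The second gives $W'-W=-\lambda\Gamma(v\otimes e)$, so
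\[
\langle e,W'-W\rangle=0,\qquad|W'-W|\le C\lambda|v|.
\]
By Cramer's rule, $\langle e,\adj(A)\eta\rangle$ depends only on the restriction of $A$ to $e^\perp$. It is therefore the same for $A$ and $A'$, and \eqref{defW} gives $j_{L'}=j_L\ne0$. Also by \eqref{defW},
\[
(\det L'-\det L)\,\eta=A'W'-AW=\langle e,W\rangle v+O(\lambda|v|).
\]
For small $\lambda$ it follows that $\det L'\ne\det L$ and that $v/|v|$ is within $C\lambda$ of $\pm\eta$. The centre is closed, so $v$ is not central if $\eta$ is not.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
An h-homomorphism $\G\to\G$ that is injective on $V_1$ is onto, hence invertible. By Theorem~\ref{degenerate}, we may therefore assume that $Df$ is invertible on a set of positive measure. Take $x$, $\cZ$ and $e$ from Lemma~\ref{face}. If $\cZ$ is a single point, Lemma~\ref{lift}(2) finishes the proof. Assume it is not.

\emph{Step 1: $\cZ$ has exactly two elements.} Let $L\ne L'$ lie in $\cZ$. Their determinants differ, so we may assume that $L$ is invertible. Write $A=A_L$ and $A_{L'}=A+v\otimes e$.

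The h-homomorphism $S=L'L^{-1}$ fixes the hyperplane $H=A(e^\perp)$ of $V_1$ pointwise, and $Sv=\tau v$, where
\[
\tau=\frac{\det A_{L'}}{\det A}=\frac{\det L'}{\det L}\ne1.
\]
Thus $V_1=H\oplus\R v$. Since $v$ is not central, there is $X\in e^\perp$ with
\begin{equation}\label{noncomm}
[AX,v]\ne0.
\end{equation}
The space $[\G,\G]$ is spanned by iterated brackets of vectors in $H\cup\{v\}$. Each nonzero bracket is an eigenvector of $S$, and its eigenvalue is a power of $\tau$ with nonnegative exponent. By \eqref{noncomm} the exponent $1$ occurs. Hence $j_S=\tau^p$ for some integer $p\ge1$.

But $j_S=j_{L'}/j_L=1$, so $\tau=-1$. Any two distinct elements of $\cZ$ thus have opposite nonzero determinants. It follows that $\cZ=\{L,L'\}$.

\emph{Step 2: every blow-up is $L$ or $L'$.} Let $F$ be a blow-up at $x$. Then $\nabla F\in\{A,A+v\otimes e\}$ almost everywhere. By Lemma~\ref{ideal},
\[
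\pi\circ F=A\circ\pi+\varphi(t_e)\,v
\]
for a Lipschitz function $\varphi\colon\R\to\R$. Fix $t\in\R$ and $b>0$, and let $X$ be as in \eqref{noncomm}. By Lemma~\ref{lift}(1), $F(z\,(aX))=F(z)\,(aAX)$ for all $z\in\G$ and $a\in\R$. For the same reason, $q=F(z)^{-1}F(z\,(be))$ is the same for all $z$ with $t_e(z)=t$. It satisfies
\[
\pi(q)=bAe+(\varphi(t+b)-\varphi(t))v.
\]

Consider the group commutators
\[
c_b=(X/b)\,(be)\,(-X/b)\,(-be),\qquad\tilde c_b=(AX/b)\,q\,(-AX/b)\,q^{-1}.
\]
If $t_e(z)=t$, then $F(zc_b)=F(z)\tilde c_b$ and $t_e(zc_b)=t$. Hence $F(zc_b^k)=F(z)\tilde c_b^k$ for every $k\ge1$. Both commutators have zero first layer, and
\[
\pi_2(c_b)=[X,e],\qquad\pi_2(\tilde c_b)=[AX,Ae]+\frac{\varphi(t+b)-\varphi(t)}{b}\,[AX,v].
\]

If $\pi(y)=0$, then $\delta_{1/\sqrt k}(y^k)\to\pi_2(y)$ as $k\to\infty$. For $b,b'>0$, divide the inequality
\[
d(\tilde c_b^k,\tilde c_{b'}^k)\le\mathrm{Lip}(F)\,d(c_b^k,c_{b'}^k)
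\]
by $\sqrt k$ and let $k\to\infty$. We obtain $\pi_2(\tilde c_b)=\pi_2(\tilde c_{b'})$. By \eqref{noncomm}, the difference quotient of $\varphi$ at $t$ does not depend on $b$. As $t$ is arbitrary, $\varphi$ is affine. So $\nabla F$ is constant, and Lemma~\ref{lift}(1) gives $F\in\{L,L'\}$.

\emph{Step 3: conclusion.} On the closed unit ball, $s\mapsto f^{x,s}$ is continuous in the uniform distance. By Step 2, its distance from $\{L,L'\}$ tends to $0$ as $s\to0$. It therefore converges to one of these two maps. That map is the only blow-up, so $f$ is differentiable at $x\in N\cap\Omega$.
\end{proof}

\subsection{Euclidean maps with a constraint}

\begin{proof}[Proof of Theorem~\ref{euclid}]
(1) Let $\mathcal J$ be the continuous representative of $\det Df$. If $\mathcal J\equiv0$, use Theorem~\ref{degenerate}. Otherwise take $x$ and $\cZ$ from Lemma~\ref{face}. The means of $\dist(Df,\cZ)$ and of $|\det Df-\mathcal J(x)|$ over $B(x,s)$ tend to $0$. By compactness, so does the mean distance from $Df$ to the set $\{L\in\cZ:\det L=\mathcal J(x)\}$. This set is a single point by Lemma~\ref{face}(2), and Lemma~\ref{lift}(2) applies.

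(2) Every rank one matrix is a multiple of the cofactor matrix of a matrix of rank $r-1$. So we can choose $B_0$ of rank $r-1$ whose cofactor matrix is not orthogonal to $C_0$. By the implicit function theorem, for every $B$ near $B_0$ some matrix $B+tC_0$ is singular.

Let $\cK=\{A:\langle C_0,A\rangle=0,\ |A|\le\|Df\|_\infty\}$ and $\Phi_0(A)=|A|^2+K\langle B_0,A\rangle$. Then \eqref{support} holds with $B=KB_0+2A_0+E+tC_0$ for any $t$. If $K$ is large, we can always choose $t$ so that $B$ is singular. Now apply Lemma~\ref{primal}.

Finally, the gradient of a $C^{1,1}$ function satisfies (2) for any nonzero skew-symmetric $C_0$.
\end{proof}

\section{Appendix}\label{appendix}

\subsection{Proof of Lemma~\ref{piola}}

We use the centre of mass mollification of \cite{KMX}. A compactly supported probability measure $\sigma$ on $\G$ has a unique \emph{barycentre} $b$, defined by $\int b^{-1}z\,d\sigma(z)=0$. Indeed, the $k$-th layer of $b^{-1}z$ is $z_k-b_k$ plus a polynomial in the lower layers. So $b$ is determined layer by layer, as a polynomial in finitely many moments of $\sigma$. The barycentre commutes with left translations and with dilations.

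Fix an even, smooth, compactly supported probability density $\varrho$ on $\G$. Let $f_\tau(x)$ be the barycentre of the image of $\varrho(y)\,dy$ under $y\mapsto f(x\delta_\tau y)$. We work on a compact subset of $\Omega$, with $\tau\le1$ small. The moments of this measure are convolutions, so $f_\tau(x)$ is smooth in $(x,\tau)$. Moreover, locally uniform convergence of maps implies local $C^1$ convergence of their mollifications in $(x,\tau)$. Since $\varrho$ is even, $L_\tau=L$ for every h-homomorphism $L$. We also have
\[
f_{\tau s}(x\delta_\tau y)=f(x)\,\delta_\tau\big((f^{x,\tau})_s(y)\big).
\]

Differentiate this identity at $(y,s)=(0,1)$. In left invariant frames,
\begin{equation}\label{scal}
df_\tau(x)=\delta_\tau\circ M_{x,\tau}\circ\delta_{1/\tau},\qquad\partial_\tau f_\tau(x)=\tau^{-1}\delta_\tau\xi_{x,\tau},
\end{equation}
where $M_{x,\tau}$ and $\xi_{x,\tau}$ are the derivatives of $(f^{x,\tau})_s(y)$ in $y$ and $s$. By the Arzel\`a--Ascoli theorem, they are bounded in terms of the Lipschitz constant of $f$. At each point of differentiability, $M_{x,\tau}\to Df(x)$ as $\tau\to0$.

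Let $X_1,\dots,X_n$ be a basis of $\G$ adapted to the layers, with degrees $d_1,\dots,d_n$. Let $\mathrm{vol}$ be the Haar volume form. The form $\alpha=\iota_\eta\mathrm{vol}$ is left invariant and closed, and $\delta_\tau^*\alpha=\tau^{Q-1}\alpha$. For an h-homomorphism $L$ we have $L^*\alpha=\iota_{W_L}\mathrm{vol}$.

Evaluate $f_\tau^*\alpha$ on the basis vectors other than $X_i$. By \eqref{scal}, the result is $\tau^{d_i-1}$ times the value of $M_{x,\tau}^*\alpha$ on the same vectors. Hence
\[
f_\tau^*\alpha\to\iota_{W_{Df}}\mathrm{vol}\qquad\text{boundedly almost everywhere as }\tau\to0.
\]
The forms $f_\tau^*\alpha$ are closed, so $W_{Df}$ has zero divergence.

By the homotopy formula, $\partial_\tau f_\tau^*\alpha=d\beta_\tau$, where $\beta_\tau=\alpha(\partial_\tau f_\tau,df_\tau\,\cdot,\dots,df_\tau\,\cdot)$. By \eqref{scal}, the value of $\beta_\tau$ on the basis vectors other than $X_i$ and $X_j$ is $O(\tau^{d_i+d_j-2})$, hence bounded. So for every smooth compactly supported $1$-form $\zeta$ and all small $\tau$,
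\[
\Big|\int\big(f_\tau^*\alpha-\iota_{W_{Df}}\mathrm{vol}\big)\wedge\zeta\Big|\le C\tau\|d\zeta\|_{L^1},
\]
with $C$ depending only on $\G$ and the Lipschitz constant of $f$. If $f_k\to F$ as in the lemma, then $(f_k)_\tau^*\alpha\to F_\tau^*\alpha$ locally uniformly for each fixed $\tau$. Letting $k\to\infty$ and then $\tau\to0$ proves the second assertion. \qed

\subsection{Proof of Lemma~\ref{ideal}}

Let $\mathfrak k$ be the linear space of those $Y\in\G$ for which $Y\varphi=0$ as a distribution. Let $Y\in\mathfrak k$ and $X\in V_1$. Then $\varphi$ is invariant under right translation by $tY$. Hence $(\mathrm{Ad}(tY)X)\varphi$ is a right translate of $X\varphi$, and is bounded uniformly in $t$. Tested against a fixed test function, it gives a bounded polynomial in $t$. The linear coefficient must vanish, so $[Y,X]\in\mathfrak k$.

Since $e^\perp\subset\mathfrak k$ and $V_2=[e^\perp,V_1]$, it follows that $\mathfrak k$ contains $V_2$, and then all higher layers. So $\varphi$ is constant on the cosets of the subgroup $\ker t_e$. These cosets are the level sets of $t_e$. \qed

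\end{document}
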